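\documentclass[a4paper,10pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\sumst}{\mathop{{\sum}^{*}}}
\newcommand{\sumsh}{\mathop{{\sum}^{\sharp}}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\begin{document}
\title{Sums of a Square, a Cube and a Term from a Thin Set}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that almost all integers are values of $x^2+y^3+g(t)$, for any
integer polynomial $g$ of degree six. This treats the critical case of a
problem studied by Davenport and Heilbronn, Roth and Vaughan. The
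values of $g$ may be replaced by any Sidon set of the same density which
is not too concentrated in residue classes. We deduce that the rational
points are Zariski dense on almost all members of certain pencils of del
Pezzo surfaces of degree one. The results are unconditional.
\end{abstract}

\section{Introduction}
This paper concerns the integers that can be written as a square plus a
cube plus a term from a thin sequence. We say that a property holds for
almost all integers if it fails for only $o(N)$ integers of modulus at
most $N$.

Davenport and Heilbronn \cite{DH}, Roth \cite{Roth} and Vaughan
\cite{V80} proved, for $k=3,4$ and $5$ respectively, that almost all
positive integers take the form $x^2+y^3+t^k$ with $x,y,t$ positive. When
$k=6$ the reciprocals of the exponents have sum $1$ and this statement is
false, since only about $0.73N$ positive triples give a value up to $N$.
If $y$ may be negative, one expects the number of representations to grow
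logarithmically with the size of the variables. Our first result shows
that this slow growth is enough.

\begin{theorem}
Let $g\in\Z[t]$ have degree $6$. Then the equation
\[x^2+y^3+g(t)=n\]
is soluble in integers for almost all $n$. In particular, almost all
integers are of the form $x^2+y^3+t^6$ with $x,y,t\in\Z$.
\end{theorem}

For $g(t)=t^6$ it was known that $N^{1-o(1)}$ integers up to $N$ are
represented, see Robert \cite{Rob}. The loss in that approach is governed
by the mean value of Hooley's $\Delta$-function. This mean value is
unbounded, although it is now known to be $O((\log\log N)^{5/2})$, by work
of Koukoulopoulos and Tao \cite{KT} and de la Bret\`eche and Tenenbaum
\cite{BT2}. The associated problem in six variables lies exactly at the
convexity barrier of the circle method, as Wooley \cite{Woo} explains.
Theorem 1 may also be compared with the theorem of Ghosh and Sarnak
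\cite{GS}, that $x^2+y^2+z^2-xyz$ represents almost all admissible
integers, and with the conditional results of Diaconu \cite{Dia} and Wang
\cite{Wang} for sums of three cubes.

No algebraic structure is needed in the third summand. For a set
$\cZ\subseteq\Z$ we write
\[\cZ(X)=\{z\in\cZ: X<|z|\le 2X\}.\]

\begin{theorem}
Suppose that there is a constant $c>0$ such that the following hold for
all large $X$.
\begin{enumerate}
\item[(i)] $\#\cZ(X)\gg X^{1/6}$.
\item[(ii)] The equation $z_1+z_2=z_3+z_4$ has $O(X^{1/3})$ solutions in
$\cZ(X)$.
\item[(iii)] The congruence $z_1\equiv z_2\pmod{d}$ has
$O(X^{1/3}d^{-c})$ solutions in $\cZ(X)$, uniformly for $d\le X^c$.
\end{enumerate}
Then almost all integers are of the form $x^2+y^3+z$ with $x,y\in\Z$ and
$z\in\cZ$.
\end{theorem}

The usual volume heuristic suggests that the exponent $1/6$ cannot be
reduced. We do not obtain an explicit rate of decay for the proportion of
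exceptions.

It is an open question whether the rational points are Zariski dense on
every del Pezzo surface of degree one over $\Q$. For the surfaces
$y^2=x^3+az^6+nw^6$ there are conditional results of V\'arilly-Alvarado
\cite{VA}, and unconditional ones for special coefficients due to
Desjardins and Naskr\k{e}cki \cite{DN}. Desjardins and Winter \cite{DW}
reduced the question for these surfaces to finding one suitable point,
and our argument supplies such a point.

\begin{theorem}
Let $a\not=0$ and $b$ be fixed integers. Then, for almost all $n$, the
rational points are Zariski dense on the surface
\[y^2=x^3+az^6+bz^3w^3+nw^6\]
in $\mathbb{P}(2,3,1,1)$.
\end{theorem}

We follow \cite{GS} in estimating a variance over many scales. This leads
us to count divisors of $y_1^3-y_2^3-z_1+z_2$ which are close to its square
root. An estimate for large values of cubic Weyl sums handles divisors
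that are smaller than this by a tiny power of a logarithm. To reach the
square root we extrapolate, using a weight with many vanishing moments.
As in Hooley's work \cite{Ho57} on a prime and two squares, the resulting
error is shown to be zero for most values of the variables, and small in
mean square.

\section{Preliminaries}
We fix a set $\cZ$ as in Theorem 2, and may suppose that $c\le 1/20$.
Condition (ii) implies that $\#\cZ(X)\ll X^{1/6}$. We take $N$ to be large
and write
\[\cL=\log N,\qquad B=N^{1/3},\qquad D=N^{1/2},\qquad \delta=10^{-3}.\]
Implied constants may depend on $\cZ$ and on an arbitrary $\ep>0$. The
notation $o(\cdot)$ refers to the limit $N\rightarrow\infty$ with all other
parameters fixed. As usual $e(x)=\exp(2\pi ix)$ and $x_+=\max(x,0)$, while
$\tau$ and $\omega$ count divisors and distinct prime factors. A starred
sum runs over reduced residues modulo $q$.

Let $S_j(q,a)=\sum_{x\bmod q}e(ax^j/q)$. We define a multiplicative
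function $\kappa$ by
\[\kappa(p^{3u+1})=3p^{-u-1/2},\qquad
\kappa(p^{3u+2})=\kappa(p^{3u+3})=p^{-u-1}\qquad(u\ge 0).\]
For $(a,q)=1$ we have
\begin{equation}\label{gauss}
|S_2(q,a)|^2\le 2q,\qquad S_3(q,a)\ll q\kappa(q)\ll q^{2/3},
\end{equation}
by \cite[Lemmas 4.3--4.5]{Vbook}. The series $\sum\kappa(q)^2q^{-\ep}$
converges, as one sees from its Euler product.

The cubes will be counted with a weight. Let $\nu_1(y)$ and $\nu_2(y)$ be
the numbers of primes dividing $y$ in the intervals
\[I_1=(\cL^{\delta},\cL^{2\delta}],\qquad I_2=(\cL^{10},\cL^{20}]\]
respectively, and put $\nu=\nu_1\nu_2$ and $\lambda=(1+\nu_1)(1+\nu_2)$.
Then $\lambda(py)\le 2\lambda(y)$ for any prime $p$. The sum of $1/p$ over
either interval tends to $\log 2$, so that
\begin{equation}\label{mom}
\sum_{y\le Y}\lambda(y)^s\le Y\prod_{p\in I_1\cup I_2}(1+2^s/p)\ll_s Y.
\end{equation}
With $\rho=(\log 2)^2$ we also have
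\begin{equation}\label{equi}
\sum_{y\le Y,\;y\equiv b\,(\mathrm{mod}\,k)}\nu(y)=\rho Y/k+o(B)
\qquad(Y\ll B)
\end{equation}
for any fixed $k$. Hooley \cite{Ho80} proved that
$y_1^3+y_2^3=y_3^3+y_4^3$ has $O(Y^{5/3+\ep})$ solutions in positive
integers up to $Y$ with $\{y_1,y_2\}\not=\{y_3,y_4\}$. Hence
\begin{equation}\label{four}
\int_0^1\Big|\sum_{y\le Y}b(y)e(\alpha y^3)\Big|^4d\alpha\ll Y^2
\qquad\mbox{whenever}\quad b(y)\ll\lambda(y).
\end{equation}

We shall use the local densities
\[s_k(m)=k^{-1}\#\{x,y\bmod k:\;x^2-y^3\equiv m\}
=\sum_{q|k}\sumst_a\gamma(a/q)e(-am/q),\]
where $\gamma(a/q)=q^{-2}S_2(q,a)S_3(q,-a)$, and their correlations
\[\fS_k(m)=k^{-1}\sum_{n\bmod k}s_k(n)s_k(n+m)
=\sum_{q|k}\sumst_a|\gamma(a/q)|^2e(am/q).\]
Note that $|\gamma(a/q)|^2\ll\kappa(q)^2/q$. We claim that there is an
absolute constant $C_0$ for which
\begin{equation}\label{inv}
k^{-1}\sum_{m\bmod k}s_k(m)^{-1}\ll(\log K)^{C_0}\qquad(k=K!,\;K\ge 2).
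\end{equation}
Let $pt_p(m)$ be the number of non-singular points of $x^2-y^3=m$ modulo
$p$. Hensel's lemma gives $s_k(m)\ge\prod_{p\le K}t_p(m)$. We have
$t_2(m)>0$ and $t_3(m)>0$, on taking $y=1$ and $x=1$ respectively. For
$p\ge 5$ Hasse's bound gives $|t_p(m)-1|\le 2p^{-1/2}<1$, and the mean of
$t_p(m)$ is $1-p^{-2}$. The mean of $t_p(m)^{-1}$ is therefore $1+O(1/p)$,
and (\ref{inv}) follows.

\section{Theorem 2---Reduction to a Counting Problem}
Theorem 2 will be derived from the following asymptotic formula, in which
\[h=y_1^3-y_2^3-z_1+z_2.\]

\begin{lemma}
Fix $C\ge 1$, and non-negative smooth functions $w$ on $\R$ and $V_1,V_2$
on $(0,\infty)$, all of compact support. For $i=1,2$ let $\cZ_i$ be a
subset of some $\cZ(X)$ with $N\le X\le CN$. Put
\[\Sigma(w)=\sum_{z_i\in\cZ_i}\sum_{y_1,y_2}\nu(y_1)\nu(y_2)
V_1(\frac{y_1}{B})V_2(\frac{y_2}{B})
\sum_{x_1,x_2}w(\log\frac{x_1+x_2}{D}),\]
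the last sum being over integers with $x_1+x_2>0$, $x_1\not=x_2$ and
$x_1^2-x_2^2=h$. Then for $k=K!$ we have
\[\Sigma(w)=\frac{\rho^2B^2}{2}\int\! w\int\! V_1\int\! V_2
\sum_{z_i\in\cZ_i}\fS_k(z_2-z_1)+O(NK^{-c/2})+o(N),\]
with an implied constant independent of $K$.
\end{lemma}

We assume this for the rest of the section. Let $J$ be a positive integer
and put $X_j=2^jN$ for $1\le j\le J$. Here implied constants will be
independent of $J$ and $K$, unless we indicate otherwise, and $N$ will be
large in terms of both. Sums over $z$ run over the union of the sets
$\cZ(X_j)$.

We fix a smooth function $W\ge 0$, supported on $[3,4]$ and with integral
$1$. For $z\in\cZ(X_j)$ we write $W_z(y)=W(y/X_j^{1/3})$. When $|n|\le 2N$
we define
\[R(n)=\sum_z\;\sum_{\substack{x,y>0\\ x^2-y^3+z=n}}\nu(y)W_z(y).\]
Every solution counted here, with $z\in\cZ(X_j)$, satisfies
\begin{equation}\label{size}
24X_j\le x^2\le 67X_j,\qquad y^3\ge 9|n-z|>0.
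\end{equation}
We shall compare $R(n)$ with
\[M_k(n)=\rho\sum_z s_k(n-z)\sigma(n,z),\qquad
\sigma(n,z)=\int\frac{W_z(y)\,dy}{2\sqrt{n-z+y^3}}.\]
For $z\in\cZ(X_j)$ we have $\sigma(n,z)\asymp X_j^{-1/6}$, whence
$\sum_z\sigma(n,z)\asymp J$. Our first aim is to show that
\begin{equation}\label{var}
\sum_{|n|\le N}(R(n)-M_k(n))^2\ll JN
\end{equation}
if $k=K!$ and $K$ is large enough in terms of $J$.

Let $w_0\ge 0$ be a fixed continuous function, equal to $1$ on $[-1,1]$
and supported on $[-2,2]$, and set
\[\mathcal{M}=\rho^2\sum_{z_1,z_2}\fS_k(z_2-z_1)
\int w_0(t/N)\sigma(t,z_1)\sigma(t,z_2)dt.\]
On splitting the variables into classes modulo $k$, and using
(\ref{equi}), we find that both $\sum w_0(n/N)M_k(n)^2$ and
$\sum w_0(n/N)R(n)M_k(n)$ are $\mathcal{M}+o(N)$.

The sum $\sum w_0(n/N)R(n)^2$ counts solutions of $x_1^2-x_2^2=h$. If
$x_1=x_2$ and $z_1=z_2\in\cZ(X_j)$, then $y_1=y_2$, and each pair
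$y_1,z_1$ allows $O(NX_j^{-1/2})$ values of $x_1$. By (\ref{mom}) these
terms contribute $O(N)$ for each $j$. If $x_1=x_2$ and $z_1\not=z_2$, then
$z_1,z_2$ determine $O(N^{\ep})$ pairs $y_1,y_2$, and the contribution is
$O_J(N^{5/6+\ep})$.

We turn to the terms with $x_1\not=x_2$ and $z_i\in\cZ(X_{j_i})$, for
given $j_1,j_2$. We use the coordinates
\[u=\log\frac{x_1+x_2}{D},\qquad \eta_i=y_i/B,\qquad \zeta_i=z_i/N,\]
which determine real numbers $x_1,x_2$ and $n$. Let $\Theta$ be the
function of these coordinates which equals
$w_0(n/N)W_{z_1}(y_1)W_{z_2}(y_2)$ when $x_1,x_2>0$, and which is zero
otherwise. By (\ref{size}) it is continuous and compactly supported, on
the region $2^{j_i}\le|\zeta_i|\le 2^{j_i+1}$.

Using a partition of unity we may approximate $\Theta$ to within $\ep$ by
a finite linear combination of products $w(u)V_1(\eta_1)V_2(\eta_2)$, each
with $\zeta_1$ and $\zeta_2$ confined to intervals. The supports can be
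kept in a compact set independent of $\ep$. We apply Lemma 1 to each
product, and also to a fixed product majorizing that compact set.
Condition (iii) and Cauchy's inequality give
\[\sum_{z_1,z_2}\fS_k(z_2-z_1)\ll_J N^{1/3}\sum_q\kappa(q)^2q^{-c}
\ll_J N^{1/3}.\]
Moreover $du=dn/(2x_1x_2)$ when the $y_i$ and $z_i$ are fixed. The terms
with $x_1\not=x_2$ therefore have total
\[\mathcal{M}+O_J(\ep N)+O_{J,\ep}(NK^{-c/2})+o(N).\]
We choose first $\ep$ and then $K$, and (\ref{var}) follows on expanding
the square.

We next replace $k$ by $k_0=K_0!$, where $2\le K_0\le K$. The part of
$M_k(n)-M_{k_0}(n)$ arising from $\cZ(X_j)$ is
\[\rho\sum_{q|k,\;q\nmid k_0}\sumst_a\gamma(a/q)e(-an/q)
\sum_{z\in\cZ(X_j)}\sigma(n,z)e(az/q).\]
The innermost sum varies by $o(1)$ on a block of $k$ consecutive values of
$n$. By orthogonality and (iii), the mean square of the whole expression
on such a block is
\[\ll\sum_{q>K_0}\kappa(q)^2q^{-c}+o(1)\ll K_0^{-c/2}.\]
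Summing over $j$ by Minkowski's inequality, we deduce from (\ref{var}) that
\begin{equation}\label{var0}
\sum_{|n|\le N}(R(n)-M_{k_0}(n))^2\ll(J+J^2K_0^{-c/2})N.
\end{equation}
On the other hand, Cauchy's inequality and (\ref{inv}) yield
\[\sum_{|n|\le N}\frac{1}{M_{k_0}(n)}\ll J^{-2}\sum_{|n|\le N}\sum_z
\frac{\sigma(n,z)}{s_{k_0}(n-z)}\ll J^{-1}N(\log K_0)^{C_0}.\]
Let $\mathcal{E}$ be the set of $n\in[-N,N]$ for which $R(n)=0$. By
H\"older's inequality and (\ref{var0}) we have
\begin{eqnarray*}
\#\mathcal{E}&\le&\Big\{\sum_{n\in\mathcal{E}}M_{k_0}(n)^2\Big\}^{1/3}
\Big\{\sum_{|n|\le N}M_{k_0}(n)^{-1}\Big\}^{2/3}\\
&\ll&N\{(J^{-1}+K_0^{-c/2})(\log K_0)^{2C_0}\}^{1/3}.
\end{eqnarray*}
This is an arbitrarily small multiple of $N$ if we take $K_0$ large, and
then $J$ large. Theorem 2 follows on changing the sign of $y$.

The next five sections prove Lemma 1. From now on implied constants may
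depend on $C,w,V_1$ and $V_2$.

\section{Lemma 1---Large Values of a Cubic Weyl Sum}
We write
\[f_i(\alpha)=\sum_y\nu(y)V_i(y/B)e(\alpha y^3),\qquad
G_i(\alpha)=\sum_{z\in\cZ_i}e(\alpha z),\]
and omit the subscript $i$ in this section and the next. The following
lemma says that large values contribute little to the fourth moment of $f$.

\begin{lemma}
If $\Pi=\cL^{\delta}$ or $\Pi=\cL^{10}$, then
\[\sum_{q\le 2D}\sumst_a\big(|f(a/q)|-\Pi^5B^{1/2}\big)_+^4
\ll NB^2\Pi^{-1/3}.\]
\end{lemma}

The proof is a truncated form of Vaughan's efficient differencing
\cite{V89}. A related treatment of large values on the fibres of
$\alpha\mapsto p^k\alpha$ appears in the work of Chow and Dietmann
\cite{CD}.

Choose $l$ so that $I_l=(\Pi,\Pi^2]$, and divide the primes of $I_l$ into
$O(\log\Pi)$ sets $\cP\subseteq(P,2P]$, with $\Pi\le P\le\Pi^2$. Then $f$
is the sum of the corresponding functions
\[F=\sum_{p\in\cP}g_p,\qquad
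g_p(\alpha)=\sum_{p|y}\nu_{3-l}(y)V(y/B)e(\alpha y^3).\]
We have $F(\alpha)=\sum b(y)e(\alpha y^3)$ with $0\le b(y)\ll\lambda(y)$.
For $p\in\cP$ we write $F=F_p^++F_p^-$, where $F_p^+$ consists of the
terms with $p|y$. According to (\ref{four}),
\begin{equation}\label{norms}
\|g_p\|_4^4+\|F_p^+\|_4^4\ll(B/P)^2,\qquad \|F'\|_4\ll NB^{1/2}.
\end{equation}
Let $E$ be the set of $\alpha\in[0,1]$ at which $|F|>P^2B^{1/2}$. We shall
show that
\begin{equation}\label{tail}
\int_E|F|^4d\alpha\ll B^2P^{-1/2}.
\end{equation}

The points at which $|F_p^+|>|F|/2$ for some $p$ contribute $O(B^2/P)$, by
(\ref{norms}). At the other points we have $|F|\le 2|F_p^-|$ for every
$p$. Let $g_p^*=|g_p|$ when $|g_p|>\frac12PB^{1/2}$, and $g_p^*=0$
otherwise. Since $\#\cP\le P$ we have $|F|\le 2\sum g_p^*$ on $E$. The
remaining contribution is therefore at most
\begin{equation}\label{rest}
16P\sum_{p\in\cP}\int_0^1(g_p^*)^2|F_p^-|^2d\alpha.
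\end{equation}
The function $g_p^*$ has period $p^{-3}$, so only those frequencies of
$|F_p^-|^2$ which are divisible by $p^3$ affect the integral. They consist
of a constant term $O(B)$, together with
\[H_p(\alpha)=\sum_{\substack{y_1^3\equiv y_2^3\,(\mathrm{mod}\,p^3)\\
y_1\not=y_2,\;p\nmid y_1y_2}}b(y_1)b(y_2)e(\alpha(y_1^3-y_2^3)).\]
Each $y_1$ confines $y_2$ to at most three classes modulo $p^3$. Thus
Hooley's bound gives
\[\|H_p\|_2^2\ll BP^{-3}\sum_yb(y)^4+B^{5/3+\ep}\ll B^2P^{-3}.\]
We also have $\|g_p^*\|_2^2\ll P^{-2}B^{-1}\|g_p\|_4^4\ll BP^{-4}$. Each
integral in (\ref{rest}) is consequently
\[\ll B\|g_p^*\|_2^2+\|g_p\|_4^2\,\|H_p\|_2\ll B^2P^{-5/2},\]
which proves (\ref{tail}).

Now let $\Gamma=(|F|-P^2B^{1/2})_+^4$, so that
$|\Gamma'|\le 4\Gamma^{3/4}|F'|$. The fractions $a/q$ are spaced at least
$(4N)^{-1}$ apart. Gallagher's inequality \cite[Lemma 1.2]{Mont}, with
(\ref{norms}) and (\ref{tail}), gives
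\[\sum_{q\le 2D}\sumst_a\Gamma(a/q)\ll
N\|\Gamma\|_1+\|\Gamma\|_1^{3/4}\|F'\|_4\ll NB^2P^{-3/8}.\]
The thresholds $P^2B^{1/2}$ have sum at most $\Pi^5B^{1/2}$, and
$(\log\Pi)^4\Pi^{-3/8}\ll\Pi^{-1/3}$. Lemma 2 now follows on adding up
the functions $F$.

\section{Lemma 1---Congruences to Large Moduli}
The distribution of $h$ in residue classes is controlled by
\[T(q)=q^{-1}\sumst_a|f(a/q)G(a/q)|^2.\]

\begin{lemma}
Uniformly for $K\ge 1/2$ we have
\begin{equation}\label{level}
\sum_{K<q\le D\cL^{-11\delta}}T(q)\ll N(K^{-c/2}+\cL^{-\delta/7}).
\end{equation}
Suppose further that $\cQ$ is a set of positive integers having
$O(x\cL^{-1/30})$ elements up to $x$, for every $x\ge N^{1/5}$. Then
\begin{equation}\label{sparse}
\sum_{\substack{q\in\cQ\\ D\cL^{-11\delta}<q\le D\cL^{14\delta}}}T(q)
\ll N\cL^{-\delta}.
\end{equation}
\end{lemma}

We deal first with $q\le N^{2/5}$. Let $m$ run over the products $p_1p_2$
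of primes $p_1\in I_1$ and $p_2\in I_2$. An incomplete cubic sum to
modulus $q$ differs from its expected value by $O(q^{1/2+\ep})$, by
\cite[Theorem 4.1]{Vbook}. Hence partial summation gives
\[f(a/q)=B\int\! V\sum_m\frac{S_3(q,am^3)}{mq}+O(q^{1/2}N^{\ep}).\]
The definition of $\kappa$ shows that
$\kappa(q/(q,m^3))\le(m,q)\kappa(q)$, and we have
$\sum_m(m,q)/m\ll(1+\omega(q))^2$. It follows that
\[T(q)\ll\{B^2\kappa(q)^2q^{\ep}+qN^{\ep}\}Z(q),\]
where $Z(q)$ counts the pairs $z,z'$ occurring in $G$ for which
$q|z-z'$. For $q\le N^c$ we have $Z(q)\ll N^{1/3}q^{-c}$, by (iii). For
larger $q$ we use $\kappa(q)^2\ll q^{-2/3}$, along with the divisor bound
\[\sum_{Q<q\le 2Q}Z(q)\ll QN^{1/6}+N^{1/3+\ep}.\]
The range $K<q\le N^{2/5}$ thus contributes
\[\ll NK^{-c/2}+N^{1-2c/3+\ep}+N^{29/30+\ep},\]
which is acceptable.

Now let $Q\ge N^{2/5}$. For any set $\mathcal{A}$ of integers in $(Q,2Q]$,
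condition (ii) and the divisor bound yield
\begin{equation}\label{G4}
\sum_{q\in\mathcal{A}}q^{-1}\sum_{a\bmod q}|G(a/q)|^4
\ll N^{1/3}\#\mathcal{A}+N^{2/3+\ep}.
\end{equation}
If $Q\le D$, Lemma 2 shows that
\[\sum_{Q<q\le 2Q}q^{-1}\sumst_a|f(a/q)|^4
\ll\Pi^{20}QB^2+Q^{-1}NB^2\Pi^{-1/3}.\]
Combining these by Cauchy's inequality, we obtain
\[\sum_{Q<q\le 2Q}T(q)\ll N(\Pi^{10}Q/D+\Pi^{-1/6}).\]
We take $\Pi=\cL^{10}$ for the $O(\cL)$ dyadic ranges with
$Q\le D\cL^{-101}$. For the remaining $O(\log\cL)$ ranges up to
$D\cL^{-11\delta}$ we take $\Pi=\cL^{\delta}$. This proves (\ref{level}).

For (\ref{sparse}) we apply the large sieve to $f^2$. By (\ref{four}) this
gives
\[\sum_{Q<q\le 2Q}q^{-1}\sumst_a|f(a/q)|^4\ll Q^{-1}(Q^2+N)B^2.\]
Taking $\mathcal{A}=\cQ\cap(Q,2Q]$ in (\ref{G4}), we see that each of the
$O(\log\cL)$ dyadic ranges contributes
\[\ll\cL^{-1/60}(Q^2+N)^{1/2}N^{1/2}\ll N\cL^{14\delta-1/60}
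\ll N\cL^{-2\delta},\]
and Lemma 3 is proved.

\section{Lemma 1---Divisors Near the Square Root}
Let $\theta\in(0,10^{-3}]$ be a constant, to be chosen in \S 8, on which
implied constants may depend. We set
\[Y_0=\exp(\cL^{\theta}),\qquad Y_1=\exp(\cL^{1-\theta}).\]
For $r\not=0$ we write $|r|=r^{\sharp}r^{\flat}$, where $r^{\sharp}$ is
the largest divisor of $r$ composed of primes from $(Y_0,Y_1]$. The symbol
$\sum^{\sharp}$ denotes a sum over the square-free positive integers
composed of such primes.

\begin{lemma}
Let $0<|z_1-z_2|\ll N$, and let $y_1,y_2$ run over positive integers up to
a fixed multiple of $B$, subject to $h\not=0$. For each $s\ge 1$ there is a
constant $C_s$, depending on $s$ alone, such that
\begin{equation}\label{tau}
\sum_{y_1,y_2}\tau(|h|)^s\ll_s B^2\cL^{C_s},\qquad
\sum_{y_1,y_2}\tau(h^{\flat})^s\ll_s B^2\cL^{C_s\theta}.
\end{equation}
There are $O(B^2Y_0^{-1/3})$ pairs for which $h^{\sharp}$ is not
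square-free. Finally, if $0\le\Phi(r)\le\tau(r)^2$ then
\begin{equation}\label{sieve}
\sum_{y_1,y_2}\Phi(h^{\sharp})\ll
B^2\cL^{2\theta-1}\sumsh_r\frac{\Phi(r)}{r}+B^2\cL^{-1}.
\end{equation}
\end{lemma}

Put $m=z_1-z_2$, and let $\varrho(d)$ be the proportion of pairs $y_1,y_2$
modulo $d$ for which $d|h$. This is multiplicative, and (\ref{gauss}) gives
\[\varrho(p^l)\ll p^{-l}\sum_{j\le l}p^j\kappa(p^j)^2.\]
Thus $\varrho(p)\ll p^{-1}$ and $\varrho(p^l)\ll p^{-2l/3}$, uniformly in
$m$. If $p\nmid 3m$ we have $\varrho(p)=p^{-1}+O(p^{-3/2})$, by Hasse's
bound. When $d\le B$, the number of our pairs with $d|h$ is
$O(B^2\varrho(d))$.

Any positive integer $r\le B^4$ is a product of at most $8$ primes
exceeding $B^{1/2}$ and at most $9$ integers not exceeding $B$. Hence
\[\tau(r)^s\ll_s\sum_{d|r,\;d\le B}\tau(d)^{9s}.\]
The sums in (\ref{tau}) are therefore $\ll B^2\prod(1+O_s(1/p))$. The
product is over all $p\le B$ in the first case, and over those outside
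$(Y_0,Y_1]$ in the second. This proves (\ref{tau}).

The proportion of pairs for which some $p\in(Y_0,Y_1]$ has $p^2|h$ or
$p|(h,m)$ is
\[\ll\sum_{p>Y_0}p^{-4/3}+\cL Y_0^{-1}\ll Y_0^{-1/3}.\]
This gives the second assertion. These pairs contribute $O(B^2\cL^{-1})$
to (\ref{sieve}), by Cauchy's inequality and (\ref{tau}). The same is true
of the pairs for which $h^{\sharp}$ is square-free and exceeds $B^{1/4}$,
since then $\omega(h^{\sharp})\ge\cL^{\theta}/12$, and so
$\Phi(h^{\sharp})\le 2^{-\cL^{\theta}/12}\tau(|h|)^3$.

For the other pairs, $r=h^{\sharp}$ is square-free, coprime to $m$, and at
most $B^{1/4}$. Given $r$, we sift the pairs with $r|h$ by those primes of
$(Y_0,Y_1]$ which do not divide $rm$. The error in counting pairs with
$rd|h$ is $O(Brd)$. The fundamental lemma of the sieve
\cite[Lemma 6.3]{IK}, with level $B^{1/8}$, shows that $h^{\sharp}=r$ for
\[\ll\frac{B^2}{r}\,\frac{\log Y_0}{\log Y_1}+B^{3/2}
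\ll\frac{B^2}{r}\cL^{2\theta-1}\]
pairs. Here the $O(\cL)$ primes dividing $rm$ alter the sieve product by
only a bounded factor, since the relevant ones exceed $Y_0$. This
establishes Lemma 4.

We now attach to each quadruple $(y_1,y_2,z_1,z_2)$ the weight
\[\varpi=\nu(y_1)\nu(y_2)V_1(y_1/B)V_2(y_2/B).\]
By (\ref{mom}) we have $\sum\varpi^s\ll_s N$. Let $\cC$ be the set of
quadruples of positive weight for which $z_1\not=z_2$, $h\not=0$, and $h$
has a divisor in $[D\cL^{-13\delta},D\cL^{\delta}]$.

\begin{lemma}
We have $\sum_{\cC}\varpi\ll N\cL^{-\delta/8}$.
\end{lemma}

We adapt Erd\H{o}s's argument for the multiplication table problem. Since
$y_1\asymp B$, there are $O(N\cL^{-\delta})$ quadruples with
$|h|<N\cL^{-\delta}$. By (\ref{sieve}) with $\Phi(r)=(3/2)^{\omega(r)}$,
the number with $\omega(h^{\sharp})>\frac32\log\cL$ is
\[\ll N\cL^{2\theta+1/2-(3/2)\log(3/2)}\ll N\cL^{-1/10}.\]
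These two classes, together with the quadruples for which $h^{\sharp}$ is
not square-free, have total weight $O(N\cL^{-\delta/2})$, by Cauchy's
inequality.

For any other member of $\cC$, either the given divisor or its cofactor
lies both in $\mathcal{I}=[D\cL^{-14\delta},D\cL^{14\delta}]$ and in
\[\cQ=\{q:\;\omega(q^{\sharp})\le\tfrac34\log\cL\}.\]
We apply the standard upper bound for non-negative multiplicative
functions \cite[Theorem 01]{HT} to $(3/4)^{\omega(q^{\sharp})}$. This
shows that the number of elements of $\cQ$ up to $x\ge N^{1/5}$ is
\[\ll x\cL^{(3/4)\log(4/3)-(1-2\theta)/4}\ll x\cL^{-1/30}.\]

From now on $T(q)$ denotes the sum of the two functions defined in \S 5
for $i=1,2$. Detecting the condition $d|h$ by additive characters, we see
that the remaining weight is at most
\[\sum_{d\in\cQ\cap\mathcal{I}}\frac1d\sum_{q|d}qT(q)
=\sum_qT(q)\sum_{l:\;ql\in\cQ\cap\mathcal{I}}\frac1l.\]
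The inner sum on the right is always $O(\log\cL)$. Every divisor of an
element of $\cQ$ is in $\cQ$. Hence the inner sum vanishes unless
$q\in\cQ$, and is $O(\cL^{-1/30}\log\cL)$ for $q\le N^{1/4}$. Lemma 5 now
follows from (\ref{sparse}) and the cases $K=1/2$ and $K=N^{1/4}$ of
(\ref{level}).

\section{Lemma 1---An Oscillating Divisor Sum}
For a real function $\psi$ we define
\[\Delta_{\psi}(r)=\sup_{u\in\R}\Big|\sum_{d|r}\psi(\log d-u)\Big|.\]

\begin{lemma}
There is an integer $A=A(\theta)$ with the following property. Let
$H=\log\cL$, and let $\psi$ be smooth and supported on $[-H,H]$, with
$|\psi|,|\psi'|,|\psi''|\le 1$. Suppose that $\int u^j\psi(u)du=0$ for
$0\le j<A$. Then
\[\sumsh_r\frac{\Delta_{\psi}(r)^2}{r}\ll\cL^{1+\theta}.\]
\end{lemma}

We use the differential inequality method of Tenenbaum \cite{Ten}. An
analogous bound, in which the cancellation comes from a Dirichlet
character, is due to de la Bret\`eche and Tenenbaum \cite{BT1}.

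Choose an integer $l\ge 3/\theta$ and put $A=4l$. Let $\phi$ be either
$\psi$ or $\psi'$. For a finite list $S=(p_1,\ldots,p_n)$ of primes, with
repetitions allowed, we write $|S|=n$ and
\[\Psi_S(u)=\sum_{I\subseteq\{1,\ldots,n\}}
\phi\Big(\sum_{i\in I}\log p_i-u\Big),\qquad
m_j(S)=\int|\Psi_S(u)|^jdu.\]
Then $|\Psi_S|,|\Psi_S'|\le 2^{|S|}$ and $m_j(S)\ll 2^{j|S|}H$. Adjoining
a prime gives
\begin{equation}\label{rec}
\Psi_{S,p}(u)=\Psi_S(u)+\Psi_S(u-\log p).
\end{equation}
We set $L(S)=m_{2l}(S)^{1/l}$. Since
$\sup|\Psi_S|^{2l}\le 2l\int|\Psi_S|^{2l-1}|\Psi_S'|$, it suffices to
prove, for both choices of $\phi$, that
\begin{equation}\label{goal}
\sumsh_r\frac{L(r)}{r}\ll H\cL^{1+2/l}.
\end{equation}
Here $r$ is identified with its list of prime factors.

Fix a smooth non-increasing function $v$, equal to $1$ on $(-\infty,1]$
and to $0$ on $[2,\infty)$. For $t_0=\frac12\cL^{\theta}\le t\le\cL$ we put
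\[\mu_t(p)=\frac1p\Big\{v(\frac{\log p}{t})-v(\frac{\log p}{t_0})\Big\},
\qquad\Lambda_t=\sum_p\mu_t(p)\le\log t+O(1).\]
We average functions of $S$ by the rule
\[\mathbb{E}_tF=e^{-\Lambda_t}\sum_{n\ge 0}\frac{1}{n!}
\sum_{p_1,\ldots,p_n}\mu_t(p_1)\cdots\mu_t(p_n)F(p_1,\ldots,p_n).\]
Thus $\mathbb{E}_t4^{|S|}=e^{3\Lambda_t}\ll t^3$, and $\mathbb{E}_{t_0}$ is
evaluation at the empty list. For symmetric $F$, differentiation gives
\begin{equation}\label{diff}
t\frac{d}{dt}\mathbb{E}_tF=\mathbb{E}_t\sum_p\beta_t(p)\{F(S,p)-F(S)\},
\end{equation}
where $\beta_t(p)=p^{-1}v_1(t^{-1}\log p)$ and $v_1(x)=-xv'(x)\ge 0$.

For any continuously differentiable $\Phi$, the Prime Number Theorem yields
\begin{equation}\label{pnt}
\sum_p\beta_t(p)\Phi(\log p)=\int v_1(s/t)\Phi(s)\frac{ds}{s}
+O(t^{-A}(\|\Phi\|_{\infty}+\|\Phi'\|_{\infty})).
\end{equation}
In particular $b_t=\sum_p\beta_t(p)=1+O(t^{-A})$. The $A$-th derivative of
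$v_1(s/t)/s$ is $O(t^{-A-1})$, the first $A$ moments of $\phi$ vanish, and
$H^{A+1}\ll t$. Applying Taylor's theorem to each term of $\Psi_S$, we
find that
\begin{equation}\label{lin}
\sum_p\beta_t(p)\Psi_S(u\pm\log p)\ll 2^{|S|}t^{-A}.
\end{equation}

We square (\ref{rec}) and use (\ref{diff}) and (\ref{lin}), obtaining
\[t\frac{d}{dt}\mathbb{E}_tm_2=\mathbb{E}_tm_2+O(Ht^{3-A}).\]
It follows that $\mathbb{E}_tm_2\ll Ht$.

Next we raise (\ref{rec}) to the power $2l$ and integrate. The two terms
which are linear in one of the summands are handled by (\ref{lin}). For
the other mixed terms we take $\Phi(s)=|\Psi_S(u-s)|^j$ in (\ref{pnt}).
The outcome is
\[b_t^{-1}\sum_p\beta_t(p)m_{2l}(S,p)\le 2m_{2l}
+O\Big(t^{-1}\sum_{j=2}^{2l-2}m_jm_{2l-j}+4^{l|S|}Ht^{-A}\Big),\]
where $m_j=m_j(S)$. H\"older's inequality gives
\[m_jm_{2l-j}\le m_2^{l/(l-1)}m_{2l}^{(l-2)/(l-1)}\qquad(2\le j\le 2l-2).\]
By Young's inequality, the right-hand side of the previous estimate is at
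most
\[3m_{2l}+O(t^{1-l}m_2^l+4^{l|S|}Ht^{-A}).\]
Since $x^{1/l}$ is concave and subadditive, we deduce that
\[b_t^{-1}\sum_p\beta_t(p)L(S,p)\le 3^{1/l}L(S)
+O(t^{1/l-1}m_2+4^{|S|}Ht^{-4}).\]
We have $b_t(3^{1/l}-1)\le 2/l$, so that (\ref{diff}) leads to
\[t\frac{d}{dt}\mathbb{E}_tL\le\frac2l\,\mathbb{E}_tL+O(Ht^{1/l}).\]
Hence $\mathbb{E}_tL\ll Ht^{2/l}$.

Finally we take $t=\cL$, in which case $\mu_t(p)=1/p$ throughout
$(Y_0,Y_1]$. The sum in (\ref{goal}) is then at most
$e^{\Lambda_t}\mathbb{E}_tL\ll H\cL^{1+2/l}$, and Lemma 6 is proved.

\section{Lemma 1---The Extrapolation}
We write $d=x_1+x_2$. The conditions on $x_1,x_2$ in Lemma 1 are
equivalent to $h\not=0$ and $h\equiv d^2\pmod{2d}$, so that
\[\Sigma(w)=\sum_{h\not=0}\varpi\sum_{d:\;2d|h-d^2}w(\log(d/D)).\]
This is linear in $w$, and makes sense for weights of either sign.

Let $A$ be as in Lemma 6 and put $U=12\delta\log\cL$. We fix smooth
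functions $\phi_0,\ldots,\phi_{A-1}$, supported on $[-1,0]$, such that for
$0\le i,j<A$ the integral $\int s^i\phi_j(s)ds$ is $1$ if $i=j$ and $0$
otherwise. We then define
\[w_1(u)=\sum_{j<A}\phi_j(u+U)\int(s+U)^jw(s)ds.\]
This function is supported on $[-U-1,-U]$, and has the same moments as $w$
of all orders less than $A$. It is $O(U^A)$, as are its first two
derivatives. We may therefore write $w-w_1=C'U^A\psi$, where $C'$ is a
constant and $\psi$ satisfies the hypotheses of Lemma 6.

We first estimate $\Sigma(\psi)$. The terms with $z_1=z_2$ contribute
$O(N^{5/6+\ep})$. For the others, the sum over $d$ vanishes unless the
quadruple is in $\cC$. The variable $d$ runs over the divisors of $h$ if
$h$ is odd, and over twice the divisors of $h/4$ if $4|h$. The sum is
empty otherwise. In every case its modulus is at most
$\tau(h^{\flat})\Delta_{\psi}(h^{\sharp})$. By H\"older's inequality these
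terms contribute at most
\[\Big\{\sum_{\cC}\varpi\Big\}^{1/4}\Big\{\sum_{\cC}\varpi^6\Big\}^{1/8}
\Big\{\sum_{\cC}\tau(h^{\flat})^8\Big\}^{1/8}
\Big\{\sum_{\cC}\Delta_{\psi}(h^{\sharp})^2\Big\}^{1/2}.\]
Lemmas 4, 5 and 6 show that this is
\[\ll N\cL^{-\delta/32+C_8\theta/8+3\theta/2}.\]
We now fix $\theta$ so small that the exponent is negative. Since $A$ is
then a constant and $U\ll\log\cL$, we conclude that
\[\Sigma(w)=\Sigma(w_1)+o(N).\]

It remains to evaluate $\Sigma(w_1)$. The quadruples with $h=0$ have total
weight $O(BN^{1/6}+N^{1/3+\ep})=O(D)$. We may thus include them at a cost
of $O(D^2\cL^{-12\delta}U^A)=o(N)$. Additive characters modulo $2d$ then give
\[\Sigma(w_1)=\sum_q\sumst_a
(f_1\overline{f_2}\,\overline{G_1}G_2)(a/q)\,\Xi(a/q)+o(N),\]
where
\[\Xi(a/q)=\sum_{d:\;q|2d}e(-ad^2/q)\frac{w_1(\log(d/D))}{2d}.\]
We always have $\Xi(a/q)\ll U^A/q$, and $\Xi(a/q)=0$ for
$q>2D\cL^{-12\delta}$. By (\ref{level}), the terms with $q>N^{1/4}$
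contribute $O(NU^A\cL^{-\delta/7})=o(N)$.

For $q\le N^{1/4}$ we use the identity
\[|S_2(q,a)|^2=q\sum_{d\bmod q,\;q|2d}e(-ad^2/q).\]
There are at most two classes in this sum. On comparing the sum over each
class with an integral, and recalling that $\int w_1=\int w$, we obtain
\[\Xi(a/q)=\frac{|S_2(q,a)|^2}{2q^2}\int w+O(N^{\ep}/D)\ll\frac1q.\]
If $q\nmid k$ then $q>K$, and so by (\ref{level}) these moduli contribute
$O(NK^{-c/2})+o(N)$. If $q|k$, then (\ref{equi}) shows that
\[f_i(a/q)=\rho B\,\frac{S_3(q,a)}{q}\int V_i+o(B).\]
These moduli therefore produce
\[\frac{\rho^2B^2}{2}\int\! w\int\! V_1\int\! V_2
\sum_{q|k}\sumst_a|\gamma(a/q)|^2(\overline{G_1}G_2)(a/q)+o(N).\]
The double sum equals $\sum\fS_k(z_2-z_1)$. This proves Lemma 1, and with
it Theorem 2.

\section{Deduction of Theorems 1 and 3}
For Theorem 1 we take $\cZ=\{g(t):t\ge t_1\}$, where $t_1\ge 1$ is chosen
so that $|g|$ is strictly increasing from $t_1$ onwards. Condition (i) is
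clear.

Browning and Heath-Brown \cite{BH} proved that, for a polynomial of degree
at least $5$, the equation $g(t)+g(t')=g(u)+g(u')$ has $o(Y^2)$ solutions
in positive integers up to $Y$ with $\{t,t'\}\not=\{u,u'\}$. This gives (ii).

Hua's bound \cite[Theorem 7.1]{Vbook} states that
$\sum_{t\bmod q}e(ag(t)/q)\ll q^{5/6+\ep}$ for $(a,q)=1$. Hence $g$ takes
each value modulo $d$ on $O(d^{5/6+\ep})$ classes. This gives (iii), with
$c=1/20$, and Theorem 1 follows.

For Theorem 3 we use the result of Desjardins and Winter \cite{DW}. This
states that the rational points are Zariski dense on a del Pezzo surface
of the given shape, with $an\not=0$, provided that
\[Y^2=X^3+at^6+bt^3+n\]
is an elliptic curve of positive rank for some rational $t\not=0$. The
surface is a smooth del Pezzo surface of degree one whenever
$n(b^2-4an)\not=0$.

We apply the argument of \S 3 with $g(t)=-at^6-bt^3$. In view of
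(\ref{size}), for almost all $n$ there are positive integers $x,y,t$ with
\[x^2=y^3+m,\qquad m=at^6+bt^3+n,\qquad y^3\ge 9|m|>0.\]
An affine rational torsion point on $Y^2=X^3+m$ has $XY=0$, or is
$(2u^2,\pm 3u^3)$ with $m=u^6$, or is $(12u^2,\pm 36u^3)$ with
$m=-432u^6$. In each case $|X|^3\le 8|m|$. The point $(y,x)$ therefore has
infinite order, which proves Theorem 3.

\end{document}
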